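\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Bifurcation of non-Fredholm maps]{Bifurcation of non-Fredholm maps; the mean Morse index and the continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bifurcation of bounded solutions of variational elliptic systems on $\R^n$ with almost periodic or, more generally, stationary coefficients, each system being considered together with its limits under translation. The linearization is in general not Fredholm, so it has neither an index bundle nor a spectral flow. We prove that for even Lagrangians the Morse index per unit volume takes their place: any change of this real number along a path of parameters forces bifurcation. No spectral gap, nondegeneracy or arithmetic condition is required. It follows that the bifurcation points of a nonlinear eigenvalue problem of this type are exactly the points of the spectrum of its linearization, including those interior to the continuous spectrum.
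\end{abstract}

\maketitle
\tableofcontents

\section{INTRODUCTION AND STATEMENTS OF THE MAIN RESULTS}

\subsection{Introduction}
This article extends linearized bifurcation theory to elliptic problems whose linearization fails to be Fredholm, possibly at every value of the parameter.

The theory asks what can be said about solutions close to a trivial branch when only the linearization $L$ along the branch is known. For Fredholm maps, Pejsachowicz \cite{Pe} showed that the image of the index bundle of $L$ under the $J$-homomorphism forces bifurcation, whatever the shape of the set where $L$ is singular, and he computed it for elliptic problems on bounded domains. An unstable refinement is studied in \cite{SW}. For gradient maps more is true. By the theorem of Krasnosel'skii, B\"ohme and Marino \cite{Kr,Bo,Ma}, completed in \cite{Ra,FR}, every isolated eigenvalue of finite multiplicity is a bifurcation point. For general families of Hessians the relevant invariant is the spectral flow \cite{FPR,PW,Wa}. All these results rest on a reduction to finite dimensions, and hence on the Fredholm property.

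On the whole space this property is lost on the essential spectrum. One would like to know which of its points are bifurcation points. For square integrable solutions the answer depends on the sign and growth of the nonlinearity, and most results concern the bottom of the spectrum or the edge of a gap \cite{St,HKS}; see \cite{EW} for a branch continued beyond the edge. For bounded solutions and periodic coefficients one can restore the Fredholm property by imposing Bloch conditions, which leads to the nonlinear Bloch waves of \cite{DU,KKS}. Aperiodic coefficients allow no such reduction. For certain random lattice models with dense point spectrum, solutions were constructed by small divisor methods \cite{AFS}. We know of no earlier criterion, depending on the linearization alone, which applies to arbitrary points of the spectrum of an aperiodic operator in several dimensions.

The linear theory suggests what to expect. The spectrum of a Schr\"odinger operator consists of the energies at which the equation, or one of its limits under translation, has a nonzero bounded solution (see \cite{Jo} for the line). We prove a nonlinear form of this principle. We have two aims.

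1) For an even elliptic Lagrangian with stationary coefficients, we show that a change of the \emph{mean Morse index} of the linearization forces bifurcation of bounded solutions. The theorem holds for quasilinear systems of any even order in any dimension.

2) For nonlinear eigenvalue problems we deduce that the bifurcation set \emph{is} the spectrum. This is the theorem of Krasnosel'skii, B\"ohme and Marino for the continuous spectrum, in the case of odd nonlinearities.

Let us describe the difficulty and the idea. The classical theorem gives solutions on every large cube. However, it does not bound their amplitude from below as the cube grows, and they may concentrate at its boundary, so nothing need survive in the limit. Minimax methods give solutions which are small in the mean but may have large isolated peaks. We use instead a descent along the gradient, during which the parameter moves slowly, with spectral conditions at both ends. This problem has positive index, proportional to the volume of the cube. We spend the whole index, through the Borsuk--Ulam theorem, on obtaining a descent of amplitude $\ep$ which attains this amplitude at a number of places proportional to the volume. In the absence of bifurcation each of these places dissipates a fixed amount of energy, while the energy available is an arbitrarily small multiple of the volume.

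The descent is a discrete version of Floer's continuation equation \cite{Fl}, whose index is the spectral flow \cite{RS}. Our use of the Borsuk--Ulam theorem is a nonlinear form of a lemma of Milman \cite{Mi}; arguments of this kind are familiar in the theory of widths \cite{Pi,CFPTT}.

The results on 1) and 2) are stated in subsections \ref{s:12} and \ref{s:13}, and proved in sections \ref{s:2} and \ref{s:3}, which carry the same titles. Subsection \ref{s:14} discusses the hypotheses and what remains open. The elliptic estimates are collected in the appendix.

\subsection{The mean Morse index and bifurcation}\label{s:12}
Let $\Omega$ be a compact metric space with a continuous action $(\om,x)\mapsto\om+x$ of $\R^n$, and let $P$ be an invariant Borel probability measure on $\Omega$. The main example is the hull of an almost periodic function, that is, the uniform closure of its translates, with its Haar measure. Let $\Lambda$ be an open connected subset of $\R^q$.

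Fix $k\ge1$. For $u\colon\R^n\to\R^m$ let $ju=(\partial^\alpha u)_{|\alpha|\le k}$ be the $k$-jet of $u$, and put
\[
\|u\|_{C^k}=\sup_x|ju(x)|,\qquad \|u\|_\infty=\max_i\sup_x|u^i(x)|.
\]
We consider a real Lagrangian $\Phi(\la,\om,\xi)$, defined for jets $\xi=(\xi_\alpha)$ in a ball about $0$, and its Euler--Lagrange system
\begin{equation}\label{eq}
f_{\la,\om}(u):=\sum_{|\alpha|\le k}(-1)^{|\alpha|}\partial^\alpha\big[\Phi_{\xi_\alpha}(\la,\om+x,ju)\big]=0\quad\text{in }\R^n .
\end{equation}
A solution is a function of class $C^k$, with jet in that ball, which satisfies \eqref{eq} in the sense of distributions. We write $D$ for the derivative in $\xi$ and $A(\la,\om)=D^2\Phi(\la,\om,0)$. Our hypotheses are the following.

\begin{itemize}
\item[$H_1)$] $\Phi$ is $C^2$ in $\xi$, and $\Phi$ and $D\Phi$ vanish at $\xi=0$. The Hessian $D^2\Phi$ is continuous in all variables and, for $\la,\mu$ in any compact subset of $\Lambda$,
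\[
|D^2\Phi(\la,\om+x,\xi)-D^2\Phi(\mu,\om,\xi)|\le C(|\la-\mu|+|x|).
\]
\item[$H_2)$] The matrix $\sum_{|\alpha|=|\alpha'|=k}A_{\alpha\alpha'}(\la,\om)\,\zeta^{\alpha+\alpha'}$ is positive definite for every $\zeta\in\R^n\setminus\{0\}$.
\item[$H_3)$] $\Phi(\la,\om,-\xi)=\Phi(\la,\om,\xi)$.
\end{itemize}

The linearization of \eqref{eq} at $u=0$ is the self-adjoint operator $L_{\la,\om}$ in $L^2(\R^n;\R^m)$ defined by the form
\[
a_{\la,\om}(v,w)=\int A(\la,\om+x)\,jv\cdot jw\,dx,\qquad v,w\in H^k(\R^n;\R^m).
\]
Its singular set $\Sigma(L)$ consists of those $\la$ for which $0$ belongs to the spectrum $\sigma(L_{\la,\om})$ for some $\om$.

\begin{definition}
A point $\la_*\in\Lambda$ is a bifurcation point of \eqref{eq} if there are $\la_i\to\la_*$, $\om_i\in\Omega$ and solutions $u_i\ne0$ of $f_{\la_i,\om_i}(u_i)=0$ with $\|u_i\|_{C^k}\to0$. The closed set of all bifurcation points is denoted by $Bif(f)$.
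\end{definition}

Translates of solutions are solutions of the translated system. Hence, if all orbits in $\Omega$ are dense, as in the almost periodic case, the $\om_i$ can be made to converge to any prescribed point.

Let $Q_R=(0,R)^n$, and let $N_{\la,\om}(s,Q)$ be the number of eigenvalues less than $s$ of the Dirichlet problem for $L_{\la,\om}$ in a cube $Q$. The integrated density of states \cite{Sh,PF} is
\begin{equation}\label{ids}
\nu_\la(s)=\sup_{R\in\N}\ R^{-n}\int_\Omega N_{\la,\om}(s,Q_R)\,dP(\om).
\end{equation}

\begin{definition}
The lower and upper mean Morse indices of $L_\la$ are
\[
i_-(\la)=\lim_{s\uparrow0}\nu_\la(s),\qquad i_+(\la)=\lim_{s\downarrow0}\nu_\la(s).
\]
\end{definition}

These are finite real numbers which depend only on the linearization. They coincide when $\nu_\la$ is continuous at $0$, whether or not $\la\in\Sigma(L)$. Here is our main result.

\begin{theorem}\label{main}
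Assume $H_1$ to $H_3$, and let $\la(t)$, $0\le t\le1$, be a Lipschitz path in $\Lambda$ such that
\[
i_-(\la(0))>i_+(\la(1)).
\]
Then the path contains a bifurcation point. More precisely, there is a constant $C$ such that for every sufficiently small $\ep>0$ at least one of the following holds.
\begin{itemize}
\item[a)] For some $(t,\om)$ the system $f_{\la(t),\om}(u)=0$ has a solution with $\|u\|_\infty=\ep$ and $\|u\|_{C^k}\le C\ep$.
\item[b)] For all $(t,\om)$ in a compact subset of $[0,1]\times\Omega$ of positive $dt\otimes P$-measure, it has a solution with $0<\|u\|_\infty<\ep$ and $\|u\|_{C^k}\le C\ep$.
\end{itemize}
\end{theorem}

The ends of the path may belong to $\Sigma(L)$. If $P$ is ergodic, b) implies that, for each $t$ in a set of positive measure, such a solution exists for almost every $\om$.

\begin{corollary}\label{dim}
Assume $H_1$ to $H_3$. If $i_-(\la)>i_+(\mu)$ for some $\la,\mu\in\Lambda$, then the covering dimension of $Bif(f)$ is at least $q-1$.
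\end{corollary}

\subsection{Bifurcation from the spectrum}\label{s:13}
We call \eqref{eq} an \emph{eigenvalue problem} if $\Lambda=\R$ and $L_{\la,\om}=L_\om-\la$. The nonlinear terms may depend on $\la$. In this case $\Sigma(L)=\bigcup_\om\sigma(L_\om)$.

\begin{theorem}\label{spec}
Let \eqref{eq} be an eigenvalue problem satisfying $H_1$ to $H_3$, and assume that $\supp P=\Omega$. Then
\[
Bif(f)=\Sigma(L).
\]
Moreover, the alternative of theorem \ref{main} holds on every compact interval which contains a point of $\Sigma(L)$ in its interior.
\end{theorem}

The condition on the support is automatic when all orbits are dense. For example, let $V$ and $W$ be Lipschitz almost periodic functions on $\R^n$, let $s>0$, and let $\Omega$ be the hull of the pair $(V,W)$. The bifurcation points of
\[
-\Delta u+V(x)u=\la u+W(x)|u|^su
\]
are then exactly the points of $\sigma(-\Delta+V)$. Nothing is assumed about the frequencies, the size of $V$, the sign of $W$, the exponent $s$, or the spectral type.

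Without $H_3$ we still obtain a converse of the local uniqueness assertion in the inverse function theorem.

\begin{corollary}\label{branch}
Let \eqref{eq} be an eigenvalue problem satisfying $H_1$ and $H_2$, with $\supp P=\Omega$. Then $\la_*\in\Sigma(L)$ if and only if there are $\la_i\to\la_*$, $\om_i\in\Omega$ and functions $u_i\ne v_i$, tending to $0$ in the norm of $C^k$, such that $f_{\la_i,\om_i}(u_i)=f_{\la_i,\om_i}(v_i)$.
\end{corollary}

\subsection{Comments}\label{s:14}

a) The variational structure is needed in theorem \ref{spec}. The equation $-u''-\la u+i|u|^2u=0$ for $u\colon\R\to\mathbb C$ is odd, and its linearization is self-adjoint with spectrum $[0,\infty)$. For a bounded solution, $\operatorname{Im}(\bar uu')$ is bounded and has derivative $|u|^4$. Thus $u$ belongs to $L^4$ and tends to $0$ at infinity. Then $\operatorname{Im}(\bar uu')$ vanishes at both ends of the line, and $u=0$.

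b) Hypothesis $H_3$ cannot be omitted from theorem \ref{main}. Take
\[
\Phi=\tfrac12(u'^2-\la u^2)+\tfrac12v'^2+vu^2+\tfrac13v^3 .
\]
Here $i_\pm(\la)=\sqrt\la/\pi$ for $\la>0$. But the second equation is $v''=u^2+v^2$, so a bounded $v$ is convex, hence constant, and $u=v=0$. We have not been able to decide whether $H_3$ is needed in theorem \ref{spec}, or in theorem \ref{main} when the ends of the path lie outside $\Sigma(L)$.

c) As in the linear principle recalled above, $\om$ is part of the conclusion. We do not claim that the solutions exist for a prescribed $\om$, nor that they are almost periodic or form a continuum.

d) For periodic coefficients the equality $Bif(f)=\Sigma(L)$ follows from the classical theorem applied on large tori. The point of theorem \ref{spec} is that no exact periodic model is needed. When $\supp P\ne\Omega$, our proof shows that $\sigma(L_\om)\subset Bif(f)$ for $\om\in\supp P$. It says nothing about spectrum of zero density, such as that of surface states.

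\section{THE MEAN MORSE INDEX AND BIFURCATION}\label{s:2}

\subsection{The mean Morse index}
We write $\|v\|_k^2=\int|jv|^2$, and $\|v\|_0$ for the $L^2$ norm. The cubes $I_z=z+(0,1)^n$, $z\in\Z^n$, will be called \emph{cells}, and
\[
\|v\|_{k,\ul}=\sup_z\|v\|_{H^k(I_z)},\qquad \|v\|_{0,\ul}=\sup_z\|v\|_{L^2(I_z)}.
\]
Functions in $H^k_0(Q)$ are extended by zero, and $B_\rho$ is the ball of radius $\rho$ about $0$. By $H_1$ and $H_2$, G{\aa}rding's inequality holds uniformly for $\om\in\Omega$ and $\la$ in a compact set: there are $\gamma,M>0$ with
\begin{equation}\label{gar}
a_{\la,\om}(v,v)\ge2\gamma\|v\|_k^2-M\|v\|_0^2,\qquad v\in H^k(\R^n;\R^m).
\end{equation}

For $p\in\N$, divide each cell into $p^n$ equal \emph{small cubes}. Let $[v]_p$ be the supremum of the moduli of the mean values of the components of $v$ over all small cubes. By Poincar\'e's inequality,
\begin{equation}\label{poi}
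\|v\|_{0,\ul}\le\sqrt m\,[v]_p+p^{-1}\|v\|_{k,\ul}.
\end{equation}
In the same way $\|v\|_0\le p^{-1}\|v\|_k$ if $[v]_p=0$. Together with \eqref{gar} and the minimax principle, this gives $N_{\la,\om}(s,Q_R)\le mp^nR^n$ for a suitable $p$ depending on $s$. So \eqref{ids} is finite. The minimax principle also shows that $N$ is lower semicontinuous in $\om$, and superadditive on disjoint subcubes. Since $P$ is invariant, the supremum in \eqref{ids} is therefore the limit as $R\to\infty$.

Given $\beta>0$, put $b=2\gamma\beta/(M+\beta)$. It follows from \eqref{gar} that, for $v\in H_0^k(Q)$,
\begin{equation}\label{sign}
\begin{aligned}
a_{\la,\om}(v,v)&\le-b\|v\|_k^2&&\text{if } a_{\la,\om}(v,v)\le-\beta\|v\|_0^2,\\
a_{\la,\om}(v,v)&\ge b\|v\|_k^2&&\text{if } a_{\la,\om}(v,v)\ge\beta\|v\|_0^2 .
\end{aligned}
\end{equation}

\begin{lemma}\label{open}
The set of pairs $(\la,\mu)$ with $i_-(\la)>i_+(\mu)$ is open.
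\end{lemma}

\begin{proof}
Choose $\beta>0$ with $\nu_\la(-\beta)>\nu_\mu(\beta)$. If $\la',\mu'$ are close to $\la,\mu$, the corresponding quadratic forms differ by at most $\frac b2\|v\|_k^2$. By \eqref{sign} and the minimax principle,
\[
\nu_{\la'}(-b/4)\ge\nu_\la(-\beta)>\nu_\mu(\beta)\ge\nu_{\mu'}(b/4).\qedhere
\]
\end{proof}

\subsection{An equioscillation lemma}
Milman's lemma says that every $K$-dimensional subspace of $c_0$ contains a nonzero vector whose norm is attained at $K$ coordinates. We need the following version for odd maps.

\begin{lemma}\label{bu}
Let $V,W$ be finite dimensional real vector spaces with $K=\dim V-\dim W\ge1$. Let $\Pi\colon V\to W$ and $S\colon V\to\R^d$ be continuous and odd, and assume that $|S(v)|_\infty\to\infty$ as $v\to\infty$. Then for each $\ep>0$ there is a $v\in V$ such that $\Pi(v)=0$, $|S(v)|_\infty=\ep$, and at least $K$ coordinates of $S(v)$ have modulus $\ep$.
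\end{lemma}

\begin{proof}
For $y\in\R^d$ let $\kappa(y)$ be the $K$-th largest of the numbers $|y_i|$, with $\kappa=0$ if $d<K$. Put
\[
y_i'=\operatorname{sgn}(y_i)\,(|y_i|-\kappa(y))_+,\qquad \Psi(y)=\Big(\sum_i i^s\,y_i'\Big)_{0\le s\le K-2}\in\R^{K-1}.
\]
The map $\Psi$ is continuous and odd. The vector $y'$ has at most $K-1$ nonzero coordinates. Hence, by the Vandermonde determinant, $\Psi(y)=0$ implies $y'=0$, that is, $\kappa(y)=|y|_\infty$.

The set $U=\{v:|S(v)|_\infty<\ep\}$ is a bounded symmetric open neighborhood of $0$. The odd map $(\Pi,\Psi\circ S)$ takes values in a space of dimension $\dim V-1$. By the Borsuk--Ulam theorem it vanishes at some $v\in\partial U$. There $\kappa(S(v))=|S(v)|_\infty=\ep$, as required.
\end{proof}

\subsection{A descent with two end conditions}\label{s:23}
Assume the hypotheses of theorem \ref{main}, and write $t$ in place of $\la(t)$. We begin with two normalizations.

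Choose $\beta>0$ with $\nu_0(-\beta)>\nu_1(\beta)$. By \eqref{ids} there is an integer $\ell$ such that $\ell^{-n}\int N_{0,\om}(-\beta,Q_\ell)\,dP>\nu_1(\beta)$. The substitution $x=\ell y$ preserves the hypotheses, the Dirichlet eigenvalues and $\|u\|_\infty$. It multiplies $\nu$ by $\ell^n$ and replaces the $C^k$ norm by an equivalent one. So we may assume that $\ell=1$:
\begin{equation}\label{tau}
\tau:=\int N_{0,\om}(-\beta,Q_1)\,dP-\nu_1(\beta)>0.
\end{equation}
The constants $\gamma,M,b$ now refer to the rescaled problem.

Next let $\eta=\min(\gamma,b/2,\eta_0)$, where $\eta_0$ is given by lemma \ref{A3}. Write $\Phi=\frac12A\xi\cdot\xi+G$. Replace $G$ by $\chi(\xi/r)G$, where $\chi$ is smooth, even, compactly supported and equal to $1$ on the unit ball. This does not change the system for $\|u\|_{C^k}<r$. By $H_1$, $D^2G\to0$ uniformly as $\xi\to0$. Hence for small $r$ the new Lagrangian, which is defined for all $\xi$, satisfies
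\begin{equation}\label{cut}
\begin{gathered}
|D^2\Phi-A|\le\eta,\qquad |\Phi(t,\om,\xi)-\Phi(t',\om,\xi)|\le C|t-t'|\,|\xi|^2,\\
|D\Phi(t,\om+x,\xi)-D\Phi(t,\om,\xi)|\le C|x|\,|\xi| .
\end{gathered}
\end{equation}
For the rest of this section $\Phi$ and $f$ refer to the new Lagrangian.

Given $\om$ and $R\in\N$, let
\[
F_t(v)=\int_{Q_R}\Phi(t,\om+x,jv)\,dx,\qquad v\in H_0^k(Q_R).
\]
In each cell contained in $Q_R$, take the Dirichlet eigenfunctions of $L_{0,\om}$ with eigenvalue less than $-\beta$. Let $V\subset H^k_0(Q_R)$ be the span of all of them. Let $W$ be the span of the Dirichlet eigenfunctions of $L_{1,\om}$ in $Q_R$ with eigenvalue less than $\beta$, and let $\pi$ be the $L^2$-orthogonal projection onto $W$. Put
\[
K_R(\om)=\dim V-\dim W .
\]
By \eqref{ids}, \eqref{tau} and the invariance of $P$,
\begin{equation}\label{K}
\int K_R(\om)\,dP\ge\tau R^n .
\end{equation}
By \eqref{sign} and \eqref{cut},
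\begin{equation}\label{ends}
F_0(v)\le-\tfrac b4\|v\|_k^2\ \text{ if } v\in V,\qquad F_1(v)\ge0\ \text{ if }\pi v=0 .
\end{equation}

Given $\ep$ and $p$, we say that $v$ is \emph{saturated} on a cell if the mean value of some component of $v$ over some small cube of that cell has modulus $\ep$.

\begin{proposition}\label{desc}
There are constants $p_0,C_1,C_2$ with the following property. Let $\ep>0$, $p\ge p_0$, $R,T\in\N$ and $t_j=j/T$, and let $\om$ be such that $K_R(\om)\ge1$. Then there are $u_0,\dots,u_T\in H^k_0(Q_R)$ and $h_1,\dots,h_T\in L^2(Q_R)$ such that:
\begin{itemize}
\item[i)] $f_{t_j,\om}(u_j)=h_j$ in $Q_R$ for $1\le j\le T$;
\item[ii)] $[u_j]_p\le\ep$ and $\|u_j\|_{k,\ul}\le C_1\ep$ for $0\le j\le T$;
\item[iii)] $u_j$ is saturated on $I_z$ for at least $K_R(\om)/(mp^n)$ pairs $(j,z)$;
\item[iv)] $\displaystyle\mathcal D:=\|u_0\|_k^2+\sum_{j=1}^T\|h_j\|_0^2\le\frac{C_2}T\sum_{j=0}^T\|u_j\|_k^2$.
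\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{gar} and \eqref{cut}, for $v,w\in H_0^k(Q_R)$,
\[
\langle f_{t,\om}(v)-f_{t,\om}(w),v-w\rangle+M\|v-w\|_0^2\ge\gamma\|v-w\|_k^2 .
\]
So, starting from any $u_0\in V$, we can define $u_j$ as the unique minimizer in $H_0^k(Q_R)$ of the strongly convex functional
\[
v\longmapsto F_{t_j}(v)+\tfrac M2\|v-u_{j-1}\|_0^2 .
\]
Each $u_j$ is a continuous function of $u_0$, and it is odd by $H_3$. Property i) holds with $h_j=M(u_{j-1}-u_j)$.

On each cell, \eqref{gar} gives $2\gamma\|u_0\|^2_{H^k(I_z)}\le M\|u_0\|^2_{L^2(I_z)}$. Combining this with lemma \ref{A1} for $j\ge1$, we get
\[
\max_j\|u_j\|_{k,\ul}\le C_0\max_j\|u_j\|_{0,\ul},
\]
where $C_0$ is independent of $\om,R,T$ and $u_0$. For $p\ge p_0:=2C_0$, inequality \eqref{poi} then yields
\begin{equation}\label{ctrl}
\max_j\|u_j\|_{k,\ul}\le C_1\max_j\,[u_j]_p,\qquad C_1=2\sqrt m\,C_0 .
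\end{equation}

Let $S(u_0)$ be the list of the mean values of all components of $u_0,\dots,u_T$ over all small cubes in $Q_R$, and let $\Pi(u_0)=\pi u_T$. By \eqref{ctrl}, lemma \ref{bu} applies. We choose $u_0$ as in that lemma. Then ii) follows from \eqref{ctrl}. Property iii) holds because a pair $(j,z)$ accounts for $mp^n$ coordinates of $S$.

Finally, compare the minimizer $u_j$ with $u_{j-1}$ and use \eqref{cut}:
\[
F_{t_j}(u_j)+\frac1{2M}\|h_j\|_0^2\le F_{t_j}(u_{j-1})\le F_{t_{j-1}}(u_{j-1})+\frac CT\|u_{j-1}\|_k^2 .
\]
We add these inequalities. Since $u_0\in V$ and $\pi u_T=0$, \eqref{ends} gives iv).
\end{proof}

\subsection{Proof of the main theorem}
Let $C_3$ be the constant of lemma \ref{A3}, and put $C=C_1C_3$. Fix $\ep$ so small that $C\ep<r$ and $C_1\ep\le1$. Let $\mathcal S$ be the set of triples $(t,\om,u)$ such that $f_{t,\om}(u)=0$ in $\R^n$ and $\|u\|_{k,\ul}\le C_1\ep$. By lemma \ref{A3} these functions $u$ satisfy $\|u\|_{C^{k,1/2}}\le C\ep$, so they solve the original system. The set $\mathcal S$ is invariant under integer translations, and it is compact for local $C^k$ convergence of $u$.

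Suppose that both a) and b) fail. We will choose constants in the order $p,\rho_0,\delta,\rho,T$, and then let $R\to\infty$.

\smallskip
\emph{Step 1: choice of $p$.} There is a $\theta>0$ such that no element of $\mathcal S$ has $\ep\le\|u\|_\infty\le(1+\theta)\ep$. Otherwise we could take a sequence with $\|u_i\|_\infty\to\ep$ and translate each $u_i$ so that it nearly attains its norm on $I_0$. A limit would satisfy a).

Fix $p\ge p_0$ with $C\sqrt n/p\le\theta$. If $(t,\om,u)\in\mathcal S$ and $[u]_p\le\ep$, then $\|u\|_\infty\le\ep+C\ep\sqrt n/p\le(1+\theta)\ep$. Therefore
\begin{equation}\label{gap}
(t,\om,u)\in\mathcal S\ \text{ and }\ [u]_p\le\ep\quad\Longrightarrow\quad\|u\|_\infty<\ep .
\end{equation}

\emph{Step 2: approximate solutions.} For $\rho>\sqrt n$, call $v\in H^k_{\loc}(\R^n;\R^m)$ a \emph{$\rho$-solution} at $(t,\om)$ if
\[
\|v\|_{k,\ul}\le C_1\ep,\qquad[v]_p\le\ep,\qquad\|f_{t,\om}(v)\|_{L^2(B_\rho)}\le1/\rho .
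\]
Let $Y_\rho$ be the set of points $(t,\om)$ at which some $\rho$-solution is saturated on $I_0$. For $\delta>0$, let $Z_{\rho,\delta}$ be the set of points at which some $\rho$-solution has $\|v\|_{H^k(I_0)}\ge\delta$. These sets decrease as $\rho$ grows. By lemma \ref{A2} they are closed, and a sequence of $\rho_i$-solutions at $(t,\om)$ with $\rho_i\to\infty$ has a subsequence converging in $H^k_{\loc}$ to some $u$ with $(t,\om,u)\in\mathcal S$ and $[u]_p\le\ep$.

By \eqref{gap} such a limit is not saturated. Hence $\bigcap_\rho Y_\rho$ is empty, and by compactness we can fix $\rho_0$ with
\begin{equation}\label{Y}
Y_{\rho_0}=\emptyset .
\end{equation}
Again by \eqref{gap}, each point of the compact set $\bigcap_\rho Z_{\rho,\delta}$ carries a solution as in b). So this set has measure zero. Given $\delta$, which will be specified at the end, we can therefore fix $\rho$ such that $Z=Z_{\rho,\delta}$ has measure less than $\delta^2$. The measures $T^{-1}\sum_{j=1}^T\delta_{t_j}\otimes P$, where $\delta_{t}$ is the unit mass at $t$, converge weakly to $dt\otimes P$. Since $Z$ is closed, for all large $T$ we have
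\begin{equation}\label{Z}
\frac1T\sum_{j=1}^TP\{\om:(t_j,\om)\in Z\}<\delta^2 .
\end{equation}

Now take $\om$ with $K_R(\om)\ge1$, and let $u_j,h_j$ be given by proposition \ref{desc}. For $j\ge1$, call a cell $I_z\subset Q_R$ \emph{$\rho$-exceptional at step $j$} if $z+B_\rho$ is not contained in $Q_R$, or if $\|h_j\|_{L^2(z+B_\rho)}>1/\rho$. The number of these cells is at most
\begin{equation}\label{exc}
c_\rho\big(R^{n-1}+\|h_j\|_0^2\big),
\end{equation}
where $c_\rho$ depends only on $\rho$ and $n$. For every other cell of $Q_R$, properties i) and ii) say that $u_j(z+\cdot)$ is a $\rho$-solution at $(t_j,\om+z)$. The same holds with $\rho_0$ in place of $\rho$.

\smallskip
\emph{Step 3: the dissipation is large.} By \eqref{Y}, for $j\ge1$ the function $u_j$ can be saturated only on $\rho_0$-exceptional cells. Each cell on which $u_0$ is saturated contributes at least $p^{-n}\ep^2$ to $\|u_0\|_0^2$. Thus iii) and \eqref{exc} give
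\begin{equation}\label{low}
K_R(\om)\le C_4\big(\mathcal D+TR^{n-1}\big).
\end{equation}
The constant $C_4$ depends on $\ep,p,\rho_0$, but not on $\delta,\rho,T,R$ or $\om$.

\smallskip
\emph{Step 4: the dissipation is small.} Let $n_j(\om)$ be the number of cells $I_z\subset Q_R$ with $(t_j,\om+z)\in Z$. If a cell is neither one of these nor $\rho$-exceptional at step $j$, then $\|u_j\|_{H^k(I_z)}<\delta$. On every cell this norm is at most $C_1\ep\le1$. Hence, for $j\ge1$,
\[
\|u_j\|_k^2\le\delta^2R^n+n_j(\om)+c_\rho\big(R^{n-1}+\|h_j\|_0^2\big).
\]
Substituting in iv), we obtain
\[
\mathcal D\le C_2\Big(\delta^2R^n+\frac1T\sum_{j=1}^Tn_j(\om)+c_\rho R^{n-1}\Big)+\frac{C_2(1+c_\rho)}T\,\mathcal D .
\]
Fix $T\ge2C_2(1+c_\rho)$ for which \eqref{Z} holds. The last term is then at most $\mathcal D/2$, and \eqref{low} gives
\begin{equation}\label{fin}
K_R(\om)\le2C_2C_4\Big(\delta^2R^n+\frac1T\sum_{j=1}^Tn_j(\om)\Big)+C_5R^{n-1},
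\end{equation}
with $C_5$ independent of $R$ and $\om$.

\smallskip
\emph{Step 5: conclusion.} Inequality \eqref{fin} is trivial when $K_R(\om)\le0$, so it holds for every $\om$. It no longer involves the functions $u_j$, and we may integrate it over $\Omega$. By \eqref{K}, \eqref{Z} and the invariance of $P$,
\[
\tau R^n\le4C_2C_4\,\delta^2R^n+C_5R^{n-1}.
\]
Letting $R\to\infty$ we get $\tau\le4C_2C_4\delta^2$. Since $\tau$, $C_2$ and $C_4$ do not depend on $\delta$, this is false for small $\delta$. The alternative is proved.

In either case there is, for every small $\ep$, a nonzero solution with $\|u\|_{C^k}\le C\ep$ at some point of the path. A limit of these points as $\ep\to0$ is a bifurcation point. This proves theorem \ref{main}.\qed

\begin{proof}[Proof of corollary \ref{dim}]
If the closed set $Bif(f)$ had dimension at most $q-2$, its complement in $\Lambda$ would be open, dense and connected \cite[Chapter IV]{HW}. By lemma \ref{open} we could take $\la$ and $\mu$ in this complement, and join them there by a polygonal path. This contradicts theorem \ref{main}.
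\end{proof}

\section{BIFURCATION FROM THE SPECTRUM}\label{s:3}

\subsection{The necessary condition}
The next proposition is based on Shnol's argument \cite{Sn}. Taking $v_i=0$, it shows that $Bif(f)\subset\Sigma(L)$.

\begin{proposition}\label{nec}
Assume $H_1$ and $H_2$. Let $\la_i\to\la$, and let $u_i\ne v_i$ tend to $0$ in the norm of $C^k$ and satisfy $f_{\la_i,\om_i}(u_i)=f_{\la_i,\om_i}(v_i)$. Then $\la\in\Sigma(L)$.
\end{proposition}

\begin{proof}
Put $w_i=(u_i-v_i)/\|u_i-v_i\|_{k,\ul}$. After integer translations and passage to a subsequence, we may assume that $\|w_i\|_{H^k(I_0)}\ge1/2$ and $\om_i\to\om$. Since $D^2\Phi-A\to0$ uniformly as $\xi\to0$, we have $L_{\la_i,\om_i}w_i\to0$ in $H^{-k}_{\loc}$. Apply lemma \ref{A2} to the quadratic Lagrangian $\frac12A\xi\cdot\xi$. It gives $w\ne0$ with $\|w\|_{k,\ul}\le1$ and $L_{\la,\om}w=0$ in the sense of distributions.

Suppose that $0\notin\sigma(L_{\la,\om})$. Then $L_{\la,\om}$ is an isomorphism from its form domain $H^k$ onto $H^{-k}$. Let $\chi$ be smooth, equal to $1$ on $B_1$ and supported in $B_2$, and put $\chi_R(x)=\chi(x/R)$. For $\varphi\in H^k$,
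\[
a_{\la,\om}(\chi_Rw,\varphi)=a_{\la,\om}(\chi_Rw,\varphi)-a_{\la,\om}(w,\chi_R\varphi).
\]
After cancellation, every term on the right contains a derivative of $\chi_R$. Hence $e(R)=\|w\|_{H^k(B_R)}$ satisfies $e(R)\le CR^{-1}e(2R)$ for $R\ge1$. Since $e(R)=O(R^{n/2})$, iteration shows that $e(R)\to0$ as $R\to\infty$. Thus $w=0$, a contradiction.
\end{proof}

\subsection{Growth of the density of states}
For an eigenvalue problem we drop $\la=0$ from the notation, so that $\nu_\la(s)=\nu(\la+s)$. The following fact is well known for Schr\"odinger operators \cite{PF}. We prove it in the generality needed here.

\begin{lemma}\label{grow}
If $\om_0\in\supp P$ and $s\in\sigma(L_{\om_0})$, then $\nu(s+\beta)>\nu(s-\beta)$ for every $\beta>0$.
\end{lemma}

\begin{proof}
Write $a'_\om(v,w)=a_\om(v,w)-s(v,w)_{L^2}$, and let $\kappa>0$ be small. Approximating a Weyl vector in $H^k$, we find $\psi\in C_c^\infty$ with $\|\psi\|_0=1$ such that
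\begin{equation}\label{weyl}
|a'_\om(\psi,\varphi)|\le\kappa\|\varphi\|_k\quad\text{for all }\varphi\in H^k
\end{equation}
holds for $\om$ in an open neighborhood $U$ of $\om_0$. We have $P(U)>0$. Translating $\psi$ and $U$, we may assume that $\supp\psi\subset(1,\ell-1)^n$ for some integer $\ell$. Choose $\chi\in C_c^\infty(Q_\ell)$ equal to $1$ on $[1,\ell-1]^n$, with bounds on its derivatives which do not depend on $\ell$.

Let $R$ be a multiple of $\ell$. Let $X_\om$ be the span of the functions $\psi(\cdot-z)$ such that $z\in\ell\Z^n$, $z+Q_\ell\subset Q_R$ and $\om+z\in U$. Then $\int\dim X_\om\,dP=P(U)(R/\ell)^n$. To the term with index $z$ we apply \eqref{weyl}, with $\varphi$ replaced by $\chi(\cdot-z)\varphi$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{weyl2}
|a'_\om(v,\varphi)|\le C\kappa\|v\|_0\|\varphi\|_k,\qquad v\in X_\om,\ \varphi\in H_0^k(Q_R),
\end{equation}
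with $C$ independent of $\kappa$, $\ell$ and $R$.

Let $\mu_i$ and $e_i$ be the Dirichlet eigenvalues and orthonormal eigenfunctions of $L_\om$ in $Q_R$. Suppose that fewer than $\dim X_\om$ eigenvalues lie in $[s-\beta,s+\beta)$. Then some nonzero $v=\sum c_ie_i\in X_\om$ is orthogonal to the corresponding eigenfunctions. Put $\varphi=\sum\operatorname{sgn}(\mu_i-s)c_ie_i$ and $\Theta=\sum|\mu_i-s|c_i^2>0$. Using \eqref{gar},
\[
a'_\om(v,\varphi)=\Theta,\qquad\|v\|_0^2\le\Theta/\beta,\qquad2\gamma\|\varphi\|_k^2\le\big(1+|s+M|/\beta\big)\Theta .
\]
This contradicts \eqref{weyl2} if $\kappa$ was chosen small enough in terms of $s$ and $\beta$. Hence
\[
N_\om(s+\beta,Q_R)-N_\om(s-\beta,Q_R)\ge\dim X_\om .
\]
Integrating and letting $R\to\infty$, we obtain $\nu(s+\beta)-\nu(s-\beta)\ge P(U)\ell^{-n}>0$.
\end{proof}

\subsection{Proof of theorem \ref{spec} and corollary \ref{branch}}
Let $s\in\Sigma(L)$ and $\la'<s<\la''$. For small $\beta>0$, lemma \ref{grow} gives
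\[
i_-(\la'')\ge\nu(s+\beta)>\nu(s-\beta)\ge i_+(\la').
\]
So theorem \ref{main} applies to the segment from $\la''$ to $\la'$. This segment can be taken arbitrarily short and $Bif(f)$ is closed, so $s\in Bif(f)$. The opposite inclusion follows from proposition \ref{nec}. This proves theorem \ref{spec}.

For corollary \ref{branch}, consider the even part $\frac12\big(\Phi(\la,\om,\xi)+\Phi(\la,\om,-\xi)\big)$ of the Lagrangian. It satisfies $H_1$ to $H_3$ and has the same linearization. Its Euler--Lagrange system is $f_{\la,\om}(u)=f_{\la,\om}(-u)$. If $\la_*\in\Sigma(L)$, theorem \ref{spec} provides the required sequences, with $v_i=-u_i$. The converse is proposition \ref{nec}.\qed

\section{APPENDIX}

\subsection{Elliptic estimates}
Here $\la$ ranges over a compact subset of $\Lambda$, and constants are uniform in $\la$ and $\om$. We assume that $\Phi$ is defined for all $\xi$, and that it satisfies the first and the last inequality of \eqref{cut} with $\eta\le\gamma$. For any two functions $v,w$ we can then write
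\begin{equation}\label{E}
D\Phi(\la,\om+x,jv)-D\Phi(\la,\om+x,jw)=(A+E)\,j(v-w),
\end{equation}
where $A=A(\la,\om+x)$ and $E=E(x)$ is a measurable matrix with $|E|\le\eta$.

\begin{lemma}\label{A1}
Let $Q$ be a cube, $v\in H^k_0(Q)$, $h\in L^2(Q)$ and $f_{\la,\om}(v)=h$ in $Q$. Then $\|v\|_{k,\ul}\le C(\|v\|_{0,\ul}+\|h\|_{0,\ul})$, with $C$ independent of $Q$.
\end{lemma}

\begin{proof}
Fix $z\in\Z^n$ and let $g(x)=\exp(-\sqrt{1+|x-z|^2})$. For $|\alpha|\le k$ we have $|\partial^\alpha g^{\pm1}|\le Cg^{\pm1}$. Put $y=gv$. Both $g\,jv$ and $g^{-1}j(gy)$ differ from $jy$ by derivatives of $y$ of order less than $k$, with bounded coefficients. Test the equation with $gy$ and use \eqref{E} with $w=0$:
\[
a_{\la,\om}(y,y)-\eta\|y\|_k^2-C\|y\|_k\|y\|_{H^{k-1}}\le\|gh\|_0\|y\|_0 .
\]
By \eqref{gar} and interpolation, $\|y\|_k\le C(\|gv\|_0+\|gh\|_0)$. The left side controls $\|v\|_{H^k(I_z)}$. The right side is at most $C(\|v\|_{0,\ul}+\|h\|_{0,\ul})$.
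\end{proof}

\begin{lemma}\label{A2}
Let $U\subset\R^n$ be open and $(\la_i,\om_i)\to(\la,\om)$. Let $v_i$ be bounded in $H^k_{\loc}(U)$, and suppose that $f_{\la_i,\om_i}(v_i)\to h$ in $H^{-k}_{\loc}(U)$. Then a subsequence converges in $H^k_{\loc}(U)$ to a solution $v$ of $f_{\la,\om}(v)=h$.
\end{lemma}

The hypothesis on the right hand sides holds, in particular, if they converge weakly in $L^2(U)$.

\begin{proof}
Along a subsequence, $d_i=v_i-v\to0$ weakly in $H^k_{\loc}(U)$ and strongly in $H^{k-1}_{\loc}(U)$, for some $v$. By dominated convergence, $f_{\la_i,\om_i}(v)\to f_{\la,\om}(v)$ in $H^{-k}_{\loc}$. Hence, for $\chi\in C_c^\infty(U)$,
\[
\langle f_{\la_i,\om_i}(v_i)-f_{\la_i,\om_i}(v),\chi^2d_i\rangle\to0 .
\]
By \eqref{E} this pairing equals $\int(A_i+E_i)\,j(\chi d_i)\cdot j(\chi d_i)+o(1)$. By \eqref{gar} it is at least $\gamma\|\chi d_i\|_k^2-o(1)$. So $d_i\to0$ in $H^k_{\loc}(U)$, and we can pass to the limit in the equation.
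\end{proof}

For the last lemma we use the interior $L^s$ estimate for strongly elliptic systems in divergence form. It is the local form of the estimate in \cite{DK} for leading coefficients of small mean oscillation, and reads as follows. Given $s\in[2,\infty)$, there are $\eta_0,C>0$ such that, if $E$ is measurable with $|E|\le\eta_0$, $g\in L^s(B_2)$, and $w\in H^k(B_2)$ satisfies
\[
\int\big((A+E)\,jw+g\big)\cdot j\varphi\,dx=0\quad\text{for all }\varphi\in C_c^\infty(B_2),
\]
then $w\in W^{k,s}(B_1)$ and
\begin{equation}\label{Ls}
\|w\|_{W^{k,s}(B_1)}\le C\big(\|w\|_{L^2(B_2)}+\|g\|_{L^s(B_2)}\big).
\end{equation}
The constants depend only on $s,n,m,k$ and on the ellipticity constant, the bound and the Lipschitz constant of $x\mapsto A(\la,\om+x)$.

\begin{lemma}\label{A3}
There is an $\eta_0>0$, depending only on $A$, with the following property. If $\eta\le\eta_0$, there is a constant $C_3$ such that every solution $v\in H^k_{\loc}$ of $f_{\la,\om}(v)=0$ in $\R^n$ satisfies $\|v\|_{C^{k,1/2}}\le C_3\|v\|_{k,\ul}$.
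\end{lemma}

\begin{proof}
Take $s=2n$ and the corresponding $\eta_0$. By \eqref{E}, estimate \eqref{Ls} applies to $v$, with $g=0$, about every point. It bounds the $W^{k,s}$ norm of $v$ on all unit balls by $C\|v\|_{k,\ul}$.

Now let $w=(v(\cdot+e)-v)/|e|$ with $0<|e|\le1$. By \eqref{E} and \eqref{cut}, $w$ satisfies a system of the same form with $|g(x)|\le C|jv(x+e)|$. Since $k\ge1$, its $L^2$ norm on balls of radius $2$ is at most $C\|v\|_{k,\ul}$. Applying \eqref{Ls} to $w$ and letting $e\to0$, we bound the $W^{k+1,s}$ norm of $v$ on all unit balls by $C\|v\|_{k,\ul}$. Morrey's inequality completes the proof.
\end{proof}

\end{document}
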